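\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Conf}{\mathsf{Conf}}
\DeclareMathOperator{\crr}{\mathsf{cr}}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\promotion}{\mathcal{P}}

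\title{Promotion matrices and boundary currents of maximal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which geodesic currents on a closed surface are rescaled limits of maximal representations into $\Sp(2n,\R)$. They are exactly the currents whose support contains no $n+1$ pairwise crossing geodesics, and each of them is already a limit of Hitchin representations. For $n=1$, this is Bonahon's form of Thurston's compactification of Teichm\"uller space.

Our main tool is the \emph{promotion matrix} of a tableau. Reading a chord diagram as a promotion matrix, we attach to it a positive configuration of flags whose cross ratios count chords. Since promotion acts on the diagram by rotation, this configuration barely depends on a base point, which lets us make it equivariant under the surface group.
\end{abstract}

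\maketitle

\section{Introduction}

Hyperbolic structures on a closed surface $S$ degenerate to measured laminations. Bonahon \cite{Bonahon} expressed this theorem of Thurston in terms of \emph{geodesic currents}, the $\pi_1(S)$-invariant measures on the set of geodesics of the universal cover. Each hyperbolic structure has a Liouville current, and the rescaled limits of these currents are exactly the currents in which no two geodesics cross.

\emph{Maximal representations} $\rho\colon\pi_1(S)\to\Sp(2n,\R)$, which include the \emph{Hitchin representations}, are higher rank analogues of hyperbolic structures. They too have currents $\mu_\rho$ \cite{Labourie,MZ}. The intersection number of $\mu_\rho$ with a closed curve $\gamma$ is the length
\begin{equation}\label{eq:length}
L_\rho(\gamma)=\log|z_1z_2\cdots z_n|,
\end{equation}
where $z_1,\dots,z_n$ are the $n$ eigenvalues of $\rho(\gamma)$ of largest modulus. We consider the problem of determining the rescaled limits of the currents $\mu_\rho$. It is an instance of the general problem of describing the boundary points of higher Teichm\"uller spaces by geometric objects on the surface (see \cite{Wienhard}).

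Burger--Iozzi--Parreau--Pozzetti \cite{BIPP} showed that every boundary point of Parreau's compactification \cite{Parreau} of the space of maximal representations gives a current, and that for $n\ge2$ these currents need not be laminations. They also treated the group $\PSL(2,\R)\times\PSL(2,\R)$ completely \cite{BIPP2}. Ouyang--Tamburelli \cite{OT} described a boundary in rank two for a different length, coming from an induced metric. Reid \cite{Reid} found restrictions on the self-intersections of the boundary currents of $\SL(n,\R)$ Hitchin components, for the length given by the top eigenvalue. Boundary points have also been described by tropical coordinates \cite{FG} and by configurations in affine buildings \cite{Le}. To our knowledge, the set of rescaled limits of the $\mu_\rho$ has not been determined for any $n\geq2$.

Our main result, Theorem~\ref{thm:main}, determines it for all $n$ and all genera: \emph{a current is a rescaled limit of maximal representations into $\Sp(2n,\R)$ if and only if its support contains no $n+1$ pairwise crossing geodesics.} Moreover, every such current is a limit of Hitchin representations.

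Necessity follows from a short matrix inequality. The work lies in building representations from a current, and the idea for this comes from tableau combinatorics. Gaetz--Pechenik--Pfannerer--Striker--Swanson \cite{GPPSS}, extending \cite{HR}, attach \emph{promotion matrices} to a rectangular tableau. These are the second differences of the partial row sums in its promotion growth diagram. They are nonnegative, they determine the tableau, and promotion rotates them. When the number of rows is even, the middle one is a perfect matching. The current $\mu_\rho$ is also a nonnegative second difference, namely that of the logarithm of a middle-dimensional determinant. We therefore treat a current as a middle promotion matrix and work backwards, in three steps:
\begin{enumerate}[(1)]
\item from a chord diagram to a tableau, and then to a positive configuration of flags (see Proposition~\ref{prop:chords});
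\item from a current to an almost invariant family of such configurations (see Proposition~\ref{prop:sampling}); and
\item from such a family to Hitchin representations (see Proposition~\ref{prop:lift}).
\end{enumerate}
The tableaux in (1) are Sundaram's symplectic oscillating tableaux \cite{Sundaram}, which embed in the fluctuating tableaux of \cite{GPPSS}. For them, the rotation property is a theorem of Pfannerer--Rubey--Westbury \cite{PRW}.

\begin{example}\label{ex:pentagram}
The chords $\{1,4\},\{3,6\},\{5,8\},\{7,10\},\{2,9\}$ cross in a $5$-cycle. No three of them cross pairwise, but they cannot be split into two noncrossing families. Their oscillating tableau and its promotion are the two rows of
\[
\begin{array}{r*{12}{c}}
T=&00&10&11&\mathbf{21}&\mathbf{20}&21&20&21&11&10&00&\\
\promotion(T)=&&00&10&\mathbf{20}&\mathbf{21}&22&21&22&21&20&10&00.
\end{array}
\]
The second difference of the sizes of the shapes vanishes on every $2\times2$ square except the bold one, where it is $3+3-2-2=2$. This square records the chord $\{1,4\}$.
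\end{example}

Section~\ref{sec:currents} recalls currents and maximal representations and proves the matrix inequality. Section~\ref{sec:positive} collects the facts we need about total positivity. Sections~\ref{sec:promotion}, \ref{sec:asymptotic}, and \ref{sec:hitchin} carry out the three steps above. Section~\ref{sec:boundary} proves the main theorem and gives some consequences.

\section{Geodesic currents and maximal representations}\label{sec:currents}

In this section we fix notation and show that $\mu_\rho$ cannot be large near $n+1$ pairwise crossing geodesics at once.

\subsection{Geodesic currents}

Let $S$ be a closed oriented hyperbolic surface and $\Gamma=\pi_1(S)$. A \emph{geodesic} is an unordered pair of distinct points of the circle $\partial\Gamma$. Two geodesics \emph{cross} if their four endpoints are distinct and alternate. A \emph{$k$-crossing} is a set of $k$ pairwise crossing geodesics. For distinct points $a,b,c,d$ in cyclic order, the \emph{box} $[a,b]\times[c,d]$ with these \emph{corners} is the set of geodesics with one end in $[a,b]$ and the other in $[c,d]$.

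\begin{definition}
A \emph{current} is a $\Gamma$-invariant Radon measure on the space of geodesics. It is \emph{$(n+1)$-noncrossing} if its support contains no $(n+1)$-crossing.
\end{definition}

Currents carry the weak-$*$ topology. To prove that $\mu_t\to\mu$, it suffices to show that every box $R$ satisfies
\begin{equation}\label{eq:weak}
\mu(\Int R)\le\liminf\mu_t(R)\le\limsup\mu_t(R)\le\mu(R).
\end{equation}
The intersection number $i(\mu,\gamma)$ with a closed curve $\gamma$ is continuous in $\mu$. If $\gamma$ fills $S$, then a set of currents on which $i(\cdot,\gamma)$ is bounded is relatively compact \cite{Bonahon}.

\subsection{Maximal representations}

The Lagrangians of $\R^{2n}$ transverse to a fixed Lagrangian $L_0$ are the graphs of symmetric $n\times n$ matrices. A tuple $(L_0,L_1,\dots,L_m)$ is \emph{monotone} if the corresponding matrices satisfy $Q_1<\dots<Q_m$ in the positive definite order. This condition is invariant under cyclic shifts. Suppose that $x\mapsto L_x$ is a monotone map defined on the corners of a box $R=[a,b]\times[c,d]$. Choose generators $\ell_x$ of $\bigwedge^nL_x$, and set
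\[
\crr(R)\coloneqq\frac12\log\left|\frac{(\ell_a\wedge\ell_c)(\ell_b\wedge\ell_d)}{(\ell_a\wedge\ell_d)(\ell_b\wedge\ell_c)}\right|
=\frac12\log\frac{\det(Q_c-Q_a)\det(Q_d-Q_b)}{\det(Q_d-Q_a)\det(Q_c-Q_b)}.
\]
This quantity is nonnegative, and it is additive when a box is cut in two. Hence it increases with $R$.

A representation $\rho\colon\Gamma\to\Sp(2n,\R)$ is \emph{maximal} if and only if there is a continuous, monotone, $\rho$-equivariant map from $\partial\Gamma$ to the space of Lagrangians. This \emph{boundary map} sends the attracting fixed point of each $\gamma\ne1$ to the attracting Lagrangian of $\rho(\gamma)$ \cite{BILW,BIW}.

\begin{theorem}[{\cite{Labourie,MZ}}]
For each maximal representation $\rho$, there is a current $\mu_\rho$ with $\mu_\rho(R)=\crr(R)$ for all boxes $R$, where $\crr$ is computed from the boundary map. It satisfies $i(\mu_\rho,\gamma)=L_\rho(\gamma)$ for all $\gamma$.
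\end{theorem}

\subsection{A collar inequality}

The next statement is in the spirit of the collar lemma of Burger--Pozzetti \cite{BP} and of the crossing restrictions in \cite{Reid}.

\begin{proposition}\label{prop:collar}
Let $I_0,\dots,I_n,J_0,\dots,J_n$ be disjoint closed arcs of $\partial\Gamma$, in this cyclic order. Every maximal representation $\rho$ into $\Sp(2n,\R)$ satisfies
\[ \min_{0\le j\le n}\mu_\rho(I_j\times J_j)\le\frac n2\log(2+6n^2). \]
\end{proposition}

\begin{proof}
Write the boundary map as $x\mapsto Q_x$, taking for $L_0$ the image of a point between $J_n$ and $I_0$. Normalize so that $Q_z=0$ for some $z$ between $I_n$ and $J_0$. If $I_j=[a,b]$ and $J_j=[c,d]$, put
\[ A_j^+=-Q_a,\qquad A_j^-=-Q_b,\qquad C_j^-=Q_c,\qquad C_j^+=Q_d. \]
Then $0<A_j^-<A_j^+$ and $0<C_j^-<C_j^+$. Let $B_j=A_j^-+C_j^-$ and $P_j=((A_j^+)^{-1}+(C_j^+)^{-1})^{-1}$. We have $P_i\le A_i^+\le A_j^-$ for $i>j$, and $P_i\le C_i^+\le C_j^-$ for $i<j$. So $P_i\le B_j$ whenever $i\ne j$. We write $P(f)=f^\top Pf$.

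We claim that $P_j\le n^2B_j$ for some $j$. If not, choose vectors $f_j$ with $P_j(f_j)>n^2B_j(f_j)$, and set $v_j=P_jf_j/\sqrt{P_j(f_j)}$. For $i\neq j$, Cauchy--Schwarz gives
\[ |f_j^\top v_i|\le\sqrt{P_i(f_j)}\le\sqrt{B_j(f_j)}<\tfrac1n\sqrt{P_j(f_j)}=\tfrac1n f_j^\top v_j. \]
Thus the $(n+1)\times(n+1)$ matrix $(f_j^\top v_i)$ is strictly diagonally dominant. Its rank is at most $n$, which is a contradiction.

Fix such a $j$ and drop it from the notation. After a congruence, $A^++C^+$ is the identity and $A^+$ is diagonal, so that $P=A^+C^+$. Split the coordinates into a first block, where $A^+\ge\frac12$, and a second block. Then $C^+_{11}\le2P_{11}$ and $A^+_{22}\le2P_{22}$. Both $A^++C^-$ and $A^-+C^+$ are at most the identity, so Fischer's inequality gives
\[ \det(A^++C^-)\le\det(2P_{22}+C^-_{22}),\qquad\det(A^-+C^+)\le\det(2P_{11}+A^-_{11}). \]
For a vector $f=f'+f''$ split according to the blocks, we have
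\[ A^-(f')\le2A^-(f)+2A^-(f'')\le2A^-(f)+4P(f''), \]
and likewise $C^-(f'')\le2C^-(f)+4P(f')$. Therefore
\[ 2P+(A^-_{11}\oplus C^-_{22})\le2B+6P\le(2+6n^2)B. \]
Taking determinants, we conclude that
\[ e^{2\mu_\rho(I\times J)}=\frac{\det(A^++C^-)\det(A^-+C^+)}{\det(A^++C^+)\det B}\le(2+6n^2)^n.\qedhere \]
\end{proof}

\section{Positive configurations of flags}\label{sec:positive}

We now recall the positivity theory of Lusztig \cite{Lusztig} and Fock--Goncharov \cite{FG}, in a metric form that suits our estimates.

\subsection{Totally positive matrices}

Take the symplectic form on $\R^{2n}$ to be antidiagonal with alternating entries $\pm1$, and let $G=\Sp(2n,\R)/\{\pm1\}$. For $h\in\R^n$, put $\hat h=(h_1,\dots,h_n,-h_n,\dots,-h_1)$, and let $e^h$ be the diagonal matrix with entries $\exp(\hat h_a)$. Call $h$ \emph{strictly dominant} if $h_1>\dots>h_n>0$.

Order the $k$-subsets of $\{1,\dots,2n\}$ by comparing their sorted elements term by term. Write $\Delta_{I,J}$ for the minor with rows $I$ and columns $J$, and $\Delta_k$ for the upper right $k\times k$ minor. Let $U$ be the group of upper unitriangular symplectic matrices, and let $U_{>0}$ be the set of $u\in U$ with $\Delta_{I,J}(u)>0$ for all $I\le J$. We fix an element $u_*\in U_{>0}$ and give $U_{>0}$ the metric
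\[ d(u,u')=\max_{I\le J}\left|\log\Delta_{I,J}(u)-\log\Delta_{I,J}(u')\right|. \]
Conjugation by $e^h$ is an isometry that moves each point by $O(|h|)$. It matters that the constant in the next lemma does not depend on the number of factors.

\begin{lemma}\label{lem:product}
For finite or convergent infinite products in $U_{>0}$, we have
\[ d\Big(\prod\nolimits_j u_j,\prod\nolimits_j u_j'\Big)\le n^2\sup\nolimits_j d(u_j,u_j'). \]
\end{lemma}

\begin{proof}
By Cauchy--Binet, a minor of a finite product is a sum of terms $\prod_j\Delta_{I_{j-1},I_j}(u_j)$ over chains $I_0\le I_1\le\cdots$. A chain of $k$-subsets has at most $k(2n-k)\le n^2$ strict steps, and every other step contributes the factor $1$. The infinite case follows by taking limits.
\end{proof}

\subsection{Configurations and shears}

A \emph{flag} is a complete flag of $\R^{2n}$ that is preserved by taking symplectic complements. Let $\E^+$ and $\E^-$ be the flags spanned by the initial and the final standard basis vectors, respectively.

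\begin{definition}
Let $X=\{x_0,\dots,x_m\}$ be a cyclically ordered set with $m\ge2$. A map $F$ from $X$ to flags is \emph{positive} if some element of $G$ carries it to
\begin{equation}\label{eq:positive}
(\E^+,\ \E^-,\ u_1\E^-,\ u_1u_2\E^-,\ \dots,\ u_1\cdots u_{m-1}\E^-),\qquad u_j\in U_{>0}.
\end{equation}
We call the $u_j$ the \emph{increments} of $F$ with \emph{base} $x_0$. Let $\Conf(X)$ be the set of positive maps modulo $G$. A map on an infinite cyclically ordered set is \emph{positive} if all its finite restrictions are.
\end{definition}

The group $G$ acts freely on positive maps. The increments are unique up to simultaneous conjugation by some $e^h$, so we may normalize the superdiagonal entries of $u_1$ to be $1$. We metrize $\Conf(X)$ by $\max_jd(u_j,u_j')$, using normalized increments. Normalizing increases this maximum by at most a constant factor.

\begin{theorem}[{\cite[Theorem~1.2 and \S\S5--8]{FG}}]\label{thm:FG}
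Positivity does not depend on the base and is preserved by restriction. Changes of base and restriction maps are Lipschitz, and $\Conf(X)$ is bi-Lipschitz to a Euclidean space. The constants depend only on $n$ and $|X|$.
\end{theorem}

In \cite{FG}, these maps are shown to be subtraction-free rational maps in Lusztig's coordinates on $U_{>0}$. This gives the form above, because subtraction-free maps are Lipschitz in logarithmic coordinates, and because Lusztig's coordinates and the minors are subtraction-free functions of each other \cite{BFZ}.

The Lagrangians of a positive map are monotone, once the overall sign of the symplectic form is chosen suitably. So $\crr(R)$ is defined on $\Conf(X)$ for each box $R$ with corners in $X$. For four points it equals $\frac12\log(\Delta_n(u_1u_2)/\Delta_n(u_1))$, so it is Lipschitz.

\begin{theorem}[{\cite[Theorem~1.15 and \S7]{FG}, \cite{BILW}}]\label{thm:hitchin}
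Suppose that $\rho\colon\Gamma\to G$ admits a positive equivariant map defined on a dense $\Gamma$-invariant subset of $\partial\Gamma$. Then $\rho$ lifts to a Hitchin representation into $\Sp(2n,\R)$, and this lift is maximal.
\end{theorem}

Let $(a,b,c,d)$ carry a positive quadruple with increments $u_1,u_2$ at the base $a$. The \emph{shear} of the diagonal $ac$, measured at $a$, is the vector $\sigma\in\R^n$ for which $e^\sigma u_1e^{-\sigma}$ and $u_2$ have the same superdiagonal. Suppose the flags at $a$ and $c$ are $\E^+$ and $\E^-$. Applying $e^h$ to the flag at $d$ then preserves the classes of both triangles and adds $h$ to the shear. It also adds $h$ to the shear measured at $c$. Indeed, it is equivalent to applying $e^{-h}$ to the flag at $b$, and an antidiagonal matrix conjugates $e^{-h}$ to $e^h$.

We view $X$ as the vertex set of a polygon. The \emph{quadrilaterals} of a triangulation are the unions of two adjacent triangles.

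\begin{lemma}[{cf.\ \cite{FG}}]\label{lem:glue}
Fix a triangulation of $X$, where $|X|\ge4$. A map on $X$ is positive if and only if it is positive on each quadrilateral. The classes of the triangles and the shears of the diagonals define a bi-Lipschitz bijection
\[ \Conf(X)\to\prod_{\text{triangles }\tau}\Conf(\tau)\times\prod_{\text{diagonals}}\R^n. \]
\end{lemma}

\begin{proof}
Cut along a diagonal and take one of its ends as the base. The list of increments is the concatenation of the lists of the two halves, each of which is determined up to conjugation by a diagonal matrix. The quadrilateral around the diagonal is positive exactly when the relative conjugation is by some $e^h$, and then its shear determines $h$. Now induct, using Theorem~\ref{thm:FG}.
\end{proof}

\subsection{Periodic configurations}\label{sec:periodic}

Let $1\ne\alpha\in\Gamma$ have attracting and repelling fixed points $\xi^+$ and $\xi^-$. A map $F$ has \emph{holonomy} $g\in G$ if $F(\alpha x)=gF(x)$ on its domain. Choose $p$ and $q$ so that $\xi^-,p,\xi^+,q$ are in cyclic order. Put $p_k=\alpha^kp$, $q_k=\alpha^kq$, and $A=\{p_k,q_k:k\in\Z\}$.

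\begin{lemma}\label{lem:strip}
Let $F$ be a positive map on $A$ with holonomy $g$. Then $g$ is conjugate to $e^h$ for a strictly dominant $h$. Sending $\xi^+$ and $\xi^-$ to the attracting and repelling flags of $g$ extends $F$ to a positive map.
\end{lemma}

\begin{proof}
Take $q_0$ as the base, with $F(p_0)=\E^-$. For $k>0$ we have $F(p_k)=z_k\E^-$, where the minors of $z_k\in U_{>0}$ weakly increase with $k$. They are bounded by those of the matrix representing $F(q_1)$. So $z_k$ converges to some $z\in U_{>0}$, and $g$ fixes $F(\xi^+)\coloneqq z\E^-$. The map is then positive on $(q_0,p_{-1},p_0,\xi^+)$. In the same way, $F(\xi^-)\coloneqq\lim F(p_{-k})$ exists, is fixed by $g$, and makes the map positive on $(q_0,\xi^-,p_0,p_1)$. By equivariance and Lemma~\ref{lem:glue}, the whole extension is positive.

Now take $\xi^+$ as the base, with $F(\xi^-)=\E^-$, so that $g$ is diagonal. If $F(p_0)=u\E^-$, then $gug^{-1}\in uU_{>0}$. Conjugation by $g$ thus strictly increases each superdiagonal entry of $u$. Hence $g=e^h$ with $h$ strictly dominant.
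\end{proof}

If $g\in G$ fixes a flag, we may move this flag to $\E^+$ and read off the diagonal of $g$. When the diagonal is $e^h$, we call $h$ the \emph{exponent} of $g$ at the flag.

\begin{lemma}\label{lem:fan}
Let $v\notin\{\xi^+,\xi^-\}$, and let $F$ be a positive map on $Y=\langle\alpha\rangle v\cup\{\xi^+\}$ with holonomy $g$.
\begin{enumerate}[(i)]
\item The element $g$ has an exponent $h$ at $F(\xi^+)$. Up to a sign depending only on $v$, it is the shear at $\xi^+$ of the quadrilateral $\{\xi^+,v,\alpha v,\alpha^2v\}$.
\item If $h$ is strictly dominant, then sending $\xi^-$ to the repelling flag of $g$ extends $F$ to a positive map.
\item Suppose that two such maps have the same strictly dominant exponent and are at distance $\delta$ on $\{\xi^+,v,\alpha v\}$. Then their extensions are at distance $O(\delta)$ on each finite $X\subset Y\cup\{\xi^-\}$, with a constant depending only on $n$ and $|X|$.
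\end{enumerate}
\end{lemma}

\begin{proof}
Take $\xi^+$ as the base, with $F(v)=\E^-$. Suppose that $\xi^+,\xi^-,v$ are in cyclic order. Positivity on $\{\xi^+,v,\alpha v,\alpha^2v\}$ forces $g=ue^h$ with $u\in U_{>0}$. The increment from $\alpha^jv$ to $\alpha^{j+1}v$ is then $u^{(j)}=e^{jh}ue^{-jh}$, which gives (i). If $h$ is strictly dominant, then $z=\cdots u^{(-2)}u^{(-1)}$ converges in $U_{>0}$, and the repelling flag is $z^{-1}\E^-$. This gives (ii). Every increment of the extension is a product of consecutive $u^{(j)}$, so (iii) follows from Lemma~\ref{lem:product}. If $v$ lies on the other side, then $g^{-1}=ue^{-h}$, and the same argument applies to the product $u\,(e^{-h}ue^h)(e^{-2h}ue^{2h})\cdots$.
\end{proof}

\section{Promotion matrices}\label{sec:promotion}

Our next aim is to turn a chord diagram into a positive configuration. Throughout this section, $D$ is a finite set of chords of a circle, with distinct endpoints and with no $(n+1)$-crossing. All other points we mark on the circle are distinct from these endpoints.

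\subsection{Chord diagrams and oscillating tableaux}

The chords separating two points $x$ and $y$ define a permutation, whose inversions are the crossing pairs. Let $\lambda(x,y)=\lambda(y,x)$ be its Robinson--Schensted shape. By Greene's theorem, the sum of the first $k$ parts of $\lambda(x,y)$ is the largest number of these chords that can be covered by $k$ noncrossing families. Hence adding a chord changes each part by at most $1$. The shape has at most $n$ rows, and we regard it as a vector in $\Z^n$. Its size $|\lambda(x,y)|$ is the number of chords separating $x$ from $y$.

Let $x_0,x_1,\dots,x_M=x_0$ go once around the circle, with $M\geq2$ and at most one endpoint between consecutive points. Write
\[ \lambda^{ij}=\lambda(x_i,x_j)\qquad\text{and}\qquad w_j=\lambda^{0j}-\lambda^{0,j-1}\in\{0,\pm\be_1,\dots,\pm\be_n\}. \]
Apart from repeated shapes, $T=(\lambda^{00},\dots,\lambda^{0M})$ is the oscillating tableau attached to $D$ by Sundaram's bijection \cite{Sundaram,CDDSY}. Its nonzero steps form a highest weight word for the crystal of the vector representation of $\Sp(2n)$. \emph{Promotion} deletes the first letter of this word, applies raising operators until the word has highest weight, and appends the letter that returns the weight to zero.

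\begin{theorem}[{\cite{PRW}}]\label{thm:PRW}
The promotion of $T$ is the oscillating tableau obtained from $D$ by moving the starting point $x_0$ past the first endpoint.
\end{theorem}

Thus $(\lambda^{ij})$ is the promotion growth diagram of $T$. For $a<b<c<d$, counting separating chords gives
\begin{equation}\label{eq:matrix}
|\lambda^{ac}|+|\lambda^{bd}|-|\lambda^{ad}|-|\lambda^{bc}|=2\,\#\{\text{chords from }[x_a,x_b]\text{ to }[x_c,x_d]\}.
\end{equation}
In the language of \cite[\S5.4]{GPPSS}, this says that $D$ plays the role of the middle promotion matrix of $T$.

\begin{corollary}\label{cor:raise}
For $i<j$, raising the word $w_{i+1}\cdots w_j$ to a highest weight word produces the weight $\lambda^{ij}$.
\end{corollary}

\begin{proof}
We may ignore the zero steps. A raising operator acts on a consecutive subword either trivially or as a raising operator. So the first $j-i$ letters of $\promotion^i(T)$ arise by raising $w_{i+1}\cdots w_j$. They form a highest weight word, and their weight is $\lambda^{ij}$ by Theorem~\ref{thm:PRW}.
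\end{proof}

\subsection{Growth diagrams and minors}

Define symplectic matrices
\[ s_j=e^{-w_j}u_*\qquad\text{and}\qquad g_j=s_1s_2\cdots s_j. \]
Their minors recover the growth diagram. This is an instance of the known relation between crystals and totally positive matrices; see \cite{BBO,GS}.

\begin{lemma}\label{lem:minors}
For $i\ne j$ and $1\le k\le n$, we have
\[ \log|\Delta_k(g_i^{-1}g_j)|=\lambda^{ij}_1+\dots+\lambda^{ij}_k+O(\log M), \]
with a constant depending only on $n$.
\end{lemma}

\begin{proof}
A symplectic matrix and its inverse have the same $|\Delta_k|$, so we may assume $i<j$. Expand $\Delta_k(s_{i+1}\cdots s_j)$ by Cauchy--Binet. There are $O(M^{n^2})$ terms, indexed by the chains $I_i\le\dots\le I_j$ from the smallest $k$-subset to the largest. Each term is positive and lies within a constant factor of $\exp(-\sum_l\langle\hat w_l,\be_{I_{l-1}}\rangle)$, where $\be_I$ is the indicator vector of $I$.

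Let $J_l$ be the image of $I_{l-1}$ under $a\mapsto2n+1-a$. Then $-\langle\hat w_l,\be_{I_{l-1}}\rangle=\langle\hat w_l,\be_{J_l}\rangle$. It follows that
\[ \log\Delta_k(s_{i+1}\cdots s_j)=N_k+O(\log M),\qquad\text{where}\qquad N_k=\max_{J_{i+1}\ge\dots\ge J_j}\ \sum_{l=i+1}^j\langle\hat w_l,\be_{J_l}\rangle. \]
Here we have dropped the condition on $J_{i+1}$, which changes the maximum by at most $2$.

Let $f$ be the piecewise linear path in $\R^{2n}$ that starts at $0$ and has steps $\hat w_{i+1},\dots,\hat w_j$. Then $N_k$ is the last passage value of $k$ disjoint paths across $f$. By the path form of Greene's theorem (\cite[\S3]{BBO}; see also \cite[\S4]{DOV}), this value is unchanged by each Pitman operator
\[ (\mathsf P_af)(s)=f(s)-\min_{r\le s}\big(f_a(r)-f_{a+1}(r)\big)\,(\be_a-\be_{a+1}). \]
The $a$th raising operator, applied as often as possible, reflects the steps at which $f_a-f_{a+1}$ reaches a new minimum. So it acts on $f$ as $\mathsf P_a\mathsf P_{2n-a}$ if $a<n$, and as $\mathsf P_n$ if $a=n$. By Corollary~\ref{cor:raise}, we may therefore assume that $f$ has weakly decreasing coordinates at all times and ends at $\hat\lambda^{ij}$. Summation by parts shows that the constant chain $J_l=\{1,\dots,k\}$ is then optimal. Thus $N_k=\lambda^{ij}_1+\dots+\lambda^{ij}_k$.
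\end{proof}

\subsection{The configuration of a chord diagram}

\begin{definition}\label{def:config}
Let $X=\{a,y_1,\dots,y_m\}$ be points of the circle in cyclic order, with $m\ge2$. For $1\le r<m$, the endpoints of $D$ cut the arc $(y_r,y_{r+1})$ into subarcs. Choose a point $z$ in each subarc, and form the ordered product
\[ u_r=\prod_z e^{-\lambda(a,z)}\,u_*\,e^{\lambda(a,z)}. \]
Let $\bc_a(D,X)\in\Conf(X)$ be the configuration with base $a$ and increments $u_1,\dots,u_{m-1}$.
\end{definition}

This definition uses only one row of the growth diagram. Part (i) below says that the choice of row hardly matters. We say that a chord \emph{separates} a set if it has points of that set on both sides.

\begin{proposition}\label{prop:chords}
Let $a\in X$ and $\varepsilon=\log(|D|+2)$. With constants depending only on $n$ and $|X|$, we have the following.
\begin{enumerate}[(i)]
\item For $b\in X$, the distance between $\bc_a(D,X)$ and $\bc_b(D,X)$ is $O(\varepsilon)$.
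\item For a box $R$ with corners in $X$, the value of $\crr(R)$ on $\bc_a(D,X)$ is $|D\cap R|+O(\varepsilon)$.
\item Adding a chord to $D$, without creating an $(n+1)$-crossing, moves $\bc_a(D,X)$ by $O(1)$.
\item Let $a\in Y\subseteq X$ with $|Y|\geq3$, and let $D_Y$ consist of the chords that separate $Y$. Then the restriction of $\bc_a(D,X)$ to $Y$ is within $O(\varepsilon)$ of $\bc_a(D_Y,Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), we may assume that $b$ immediately precedes $a$ in $X$. Let the points $x_j$ consist of $X$ and one point in each arc cut out by $X$ and the endpoints of $D$. Choose $x_0$ between $b$ and $a$. The flags $F_j=g_j\E^-$, for $0\leq j\leq M$, form a positive tuple. We show that its restriction to $X$ is within $O(\varepsilon)$ of both $\bc_a(D,X)$ and $\bc_b(D,X)$.

Let $x_i$ be $a$ or $b$, so that the other points of $X$ have indices all larger than $i$ or all smaller than $i$. We take $F_i$ as the base. By Theorem~\ref{thm:FG}, there is an antidiagonal symplectic matrix $\omega$ with entries $\pm1$ for which we can factor
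\[ \omega g_i^{-1}g_j=z_j\,e^{-h_j}\,l_j\qquad(j\ne i), \]
where $z_j\in U$, the matrix $l_j$ is lower triangular with diagonal entries $\pm1$, and $z_j^{-1}z_{j+1}\in U_{>0}$ whenever $i\notin\{j,j+1\}$. The matrices $z_j^{-1}z_{j+1}$ are the increments with base $F_i$. Comparing lower right $k\times k$ minors shows that the first $k$ coordinates of $h_j$ sum to $\log|\Delta_k(g_i^{-1}g_j)|$. By Lemma~\ref{lem:minors},
\begin{equation}\label{eq:busemann}
h_j=\lambda^{ij}+O(\varepsilon).
\end{equation}

We claim that $\zeta_j=e^{h_j}z_j^{-1}z_{j+1}e^{-h_j}$ lies in a compact subset of $U_{>0}$ that depends only on $n$. Put $E=g_j^{-1}F_i$. Then
\begin{equation}\label{eq:zeta}
l_jE=\E^+\qquad\text{and}\qquad\zeta_j\E^-=l_js_{j+1}\E^-.
\end{equation}
Let $\mathcal N$ be the compact set of flags with nonnegative Pl\"ucker coordinates. By Cauchy--Binet, each of the matrices $s_1,\dots,s_M$ maps $\mathcal N$ to flags of $\mathcal N$ that are transverse to $\E^-$. If $i\ge j+2$, then $E$ lies in $s_{j+1}s_{j+2}\mathcal N$, which is a compact set of flags transverse to both $\E^-$ and $s_{j+1}\E^-$. If $i\le j-1$, then $E$ lies in $s_j^{-1}\epsilon\mathcal N$, where $\epsilon=\operatorname{diag}(1,-1,\dots,1,-1)$. This set has the same property, because $\epsilon u_*^{-1}\epsilon\in U_{>0}$.

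The matrices $s_1,\dots,s_M$ take at most $2n+1$ values. Given $s_{j+1}$ and the diagonal signs of $l_j$, the equations \eqref{eq:zeta} determine $l_j$ and $\zeta_j$ as continuous functions of $E$ on these compact sets. Moreover, $\zeta_j\E^-$ is always transverse to $\E^-$. So $\zeta_j$ is bounded, and its upper right minors are bounded away from zero. A totally nonnegative unitriangular matrix whose upper right minors are nonzero has $\Delta_{I,J}>0$ for all $I\le J$ \cite{Lusztig,BFZ}. This proves the claim.

By the claim and \eqref{eq:busemann}, each increment $z_j^{-1}z_{j+1}$ is within $O(\varepsilon)$ of $e^{-\lambda^{ij}}u_*e^{\lambda^{ij}}$. Between two consecutive points of $X\setminus\{x_i\}$, the latter matrices are the factors in Definition~\ref{def:config}, with the first one repeated. Since $d(u_*^2,u_*)=O(1)$, Lemma~\ref{lem:product} proves (i).

For (ii), let $\ell_j=g_j(\be_{n+1}\wedge\dots\wedge\be_{2n})$. Then $|\ell_i\wedge\ell_j|=|\Delta_n(g_i^{-1}g_j)|$ for all $i,j$. By Lemma~\ref{lem:minors} and \eqref{eq:matrix}, the estimate holds for the flags $F_j$. It passes to $\bc_a(D,X)$ because $\crr(R)$ is Lipschitz.

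For (iii), each factor $e^{-\lambda}u_*e^\lambda$ is replaced by a product of at most three factors $e^{-\lambda'}u_*e^{\lambda'}$, where each $\lambda'-\lambda$ has entries in $\{0,\pm1\}$. Such a product is within $O(1)$ of the old factor, so Lemma~\ref{lem:product} applies.

For (iv), the same argument shows that the restriction is within $O(1)$ of $\bc_a(D,Y)$, since the points of $X\setminus Y$ only cause factors to be repeated. Now let $b,b'$ be consecutive points of $Y$. Deleting all chords with both ends in the arc $(b,b')$ does not change $\bc_b(D,Y)$. We do this for each of the $|Y|$ arcs in turn, using (i) to change the base.
\end{proof}

\section{Asymptotic configurations}\label{sec:asymptotic}

We next pass from finite chord diagrams to currents. From now on, $t$ is a positive integer that tends to infinity.

\subsection{Agreement and gluing}

Two sequences in $\Conf(X)$, indexed by $t$, \emph{agree} if their distance is $o(t)$. By Lemma~\ref{lem:glue}, two sequences agree as soon as they agree on each quadrilateral of one triangulation.

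\begin{definition}
Let $\Xi\subseteq\partial\Gamma$ be $\Gamma$-invariant. An \emph{asymptotic configuration} $\bx$ on $\Xi$ assigns a sequence $\bx_t(X)\in\Conf(X)$ to each finite $X\subset\Xi$ with $|X|\ge3$, in such a way that
\begin{itemize}
\item the restriction of $\bx_t(X)$ to $Y\subseteq X$ agrees with $\bx_t(Y)$; and
\item for $\gamma\in\Gamma$, the sequence $\bx_t(\gamma X)$ agrees with $\bx_t(X)$ under the identification $\gamma\colon X\to\gamma X$.
\end{itemize}
A sequence of positive maps $F_t$ \emph{agrees with $\bx$ on} $Y\subseteq\Xi$ if it does so on each finite subset of $Y$.
\end{definition}

\begin{lemma}\label{lem:equivariant}
Let $Y\subseteq\Xi$ be the vertex set of a triangulated ideal polygon, possibly infinite, whose dual graph is a tree. Suppose that a subgroup $\Lambda\le\Gamma$ preserves the triangulation and acts freely on its edges and triangles. Then there are homomorphisms $\Lambda\to G$ and equivariant positive maps $F_t$ on $Y$ that agree with $\bx$.
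\end{lemma}

\begin{proof}
Choose one triangle and one oriented diagonal in each orbit. Give them the class and the shear that they have in $\bx_t$, and extend these data by invariance. By Lemma~\ref{lem:glue}, they define a positive map $F_t$, which is unique up to a unique element of $G$. This uniqueness provides the homomorphism. Since $\bx$ is invariant, $F_t$ agrees with $\bx$ on each quadrilateral, and hence on each finite subpolygon.
\end{proof}

\subsection{Sampling a current}

A current need not have an invariant discretization. It does have a random discretization whose law is invariant, and this is enough because the resulting configuration is concentrated.

\begin{proposition}\label{prop:sampling}
Let $\mu$ be an $(n+1)$-noncrossing current. There is a dense orbit $\Xi\subset\partial\Gamma$ of points with trivial stabilizer and an asymptotic configuration $\bx$ on $\Xi$ such that
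\begin{equation}\label{eq:boxes}
\crr(R)=t\mu(R)+o(t)
\end{equation}
on $\bx_t$, for every box $R$ with corners in $\Xi$.
\end{proposition}

\begin{proof}
All but countably many points $o\in\partial\Gamma$ have trivial stabilizer and are endpoints of only a $\mu$-null set of geodesics. Fix such a point and let $\Xi=\Gamma o$. Like every orbit, it is dense. We discard the null set of geodesics with an endpoint in $\Xi$.

Choose closed arcs $N_t$ that contain $o$ in their interiors and shrink to $o$, and put $N_t(\gamma o)=\gamma N_t$. For finite $X\subset\Xi$, let $K_t(X)$ be the set of geodesics that separate $X$ and do not have both ends in a single arc $N_t(x)$ with $x\in X$. This set is relatively compact, so it has finite measure. There are countably many $X$. By letting $N_t$ shrink slowly enough, we may assume that $\mu(K_t(X))\le\sqrt t$ for each $X$ and all large $t$.

Sample a Poisson process of geodesics with intensity $t\mu$, and let $D_t(X)$ be the multiset of its points in $K_t(X)$. If some of these geodesics share an endpoint, pull their ends apart so that they do not cross. Then $D_t(X)$ is a chord diagram. It has no $(n+1)$-crossing, since almost surely all sampled geodesics lie in the support of $\mu$. With probability tending to $1$, it has at most $t^2$ chords.

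Fix $a\in X$, identify $\Conf(X)$ with a Euclidean space as in Theorem~\ref{thm:FG}, and let $\bx_t(X)$ be the expectation of $\bc_a(D_t(X),X)$. The Poincar\'e inequality \cite[Theorem~18.7]{LP} says that a function of a Poisson process that changes by at most $C$ when a point is added has variance at most $C^2$ times the total intensity. By Proposition~\ref{prop:chords}(iii), each coordinate of $\bc_a(D_t(X),X)$ therefore has variance $O(t^{3/2})$. Together with Proposition~\ref{prop:chords}(i), this shows that, with probability tending to $1$,
\begin{equation}\label{eq:concentration}
d\big(\bc_b(D_t(X),X),\bx_t(X)\big)\le t^{4/5}\qquad\text{for all }b\in X.
\end{equation}

Let $Y\subseteq X$. For large $t$, the arcs $N_t(x)$ with $x\in X$ are disjoint. The chords of $D_t(X)$ that separate $Y$ are then exactly those of $D_t(Y)$. So Proposition~\ref{prop:chords}(iv) and \eqref{eq:concentration} show that $\bx$ is compatible with restriction. Next, $K_t(\gamma X)=\gamma K_t(X)$, so $D_t(\gamma X)$ has the same law as $\gamma D_t(X)$. By \eqref{eq:concentration}, $\bx$ is invariant.

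Finally, let $X$ be the set of corners of $R$. For large $t$ we have $R\subseteq K_t(X)$, so $|D_t(X)\cap R|$ is a Poisson variable with mean $t\mu(R)$. Now \eqref{eq:boxes} follows from Proposition~\ref{prop:chords}(ii) and \eqref{eq:concentration}.
\end{proof}

\section{Hitchin representations}\label{sec:hitchin}

Lemma~\ref{lem:equivariant} cannot be applied to $\Gamma$ itself, which is not free. We therefore cut $S$ along a curve, use a triangulation that spirals toward the cut, and reglue, following the pattern of \cite[\S7]{FG} and \cite{BD}. The main concern is to make the two boundary holonomies match exactly while keeping all errors of size $o(t)$.

Let $\bx$ be an asymptotic configuration on an orbit $\Xi$ of points with trivial stabilizer. Let $\alpha\in\Gamma$ represent a nonseparating simple closed geodesic, and let $\Theta=\Gamma\xi^+\sqcup\Gamma\xi^-$ be the set of endpoints of its lifts. We use the notation of Section~\ref{sec:periodic}, with $p,q\in\Xi$.

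\subsection{Adding the fixed points}

The triangles $\{p_{k-1},p_k,q_k\}$ and $\{p_{k-1},q_{k-1},q_k\}$ form an $\alpha$-invariant triangulation of $A$. Lemma~\ref{lem:equivariant} gives positive maps $H_t$ on $A$, with holonomies $g_t$, that agree with $\bx$. By Lemma~\ref{lem:strip}, they extend to $\xi^\pm$, and $g_t$ has a strictly dominant exponent $h_t$ at $H_t(\xi^+)$.

\begin{lemma}\label{lem:extend}
There is an extension of $\bx$ to an asymptotic configuration on $\Xi\cup\Theta$ that agrees with $H_t$ on $A\cup\{\xi^+,\xi^-\}$.
\end{lemma}

\begin{proof}
Let $X\subset\Xi\cup\Theta$ be finite. For each $\eta=\gamma\xi^\pm$ in $X$, choose a large $k$ and consider the triangle
\[ \tau_\eta=\gamma\{p_{\pm(k-1)},\,p_{\pm k},\,q_{\pm k}\}. \]
When the $k$ are large, these triangles lie in disjoint small arcs around the points $\eta$, and these arcs contain no other points of $X$. Let $Y\subset\Xi$ be the union of $X\cap\Xi$ and the triangles $\tau_\eta$. The polygon $X\cup Y$ is obtained from $Y$ by attaching, for each $\eta$, a triangle with apex $\eta$ to a side of $\tau_\eta$. Since $\bx$ and $H_t$ agree on $A$, Lemma~\ref{lem:glue} gives a sequence in $\Conf(X\cup Y)$ that agrees with $\bx$ on $Y$ and with the $\gamma$-translate of $H_t$ on each quadrilateral $\tau_\eta\cup\{\eta\}$. This sequence is unique up to agreement. Let $\bx_t(X)$ be its restriction to $X$.

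We check that the choice of $k$ does not matter. Given $k<k'$, carry out the construction with $k'$, but include in $Y$ all points $\gamma p_{\pm j}$ and $\gamma q_{\pm j}$ with $k-1\le j\le k'$. These points and $\eta$ form a polygon with a triangulation whose quadrilaterals all lie in $\gamma A$, except for the one containing $\eta$. So the result agrees with the translate of $H_t$ on this whole polygon. By uniqueness, it restricts to the sequence constructed with $k$.

Replacing $\gamma$ by $\gamma\alpha$ only shifts $k$, so the choice of $\gamma$ does not matter either. Compatibility with restriction, invariance, and agreement with $H_t$ now follow from the uniqueness.
\end{proof}

\subsection{Cutting and regluing}

The lifts of our closed geodesic cut the hyperbolic plane into regions. Let $\Omega$ be the region adjacent to the axis of $\alpha$ on the side of $p$, and let $\Gamma'$ be its stabilizer. Choose $\beta\in\Gamma$ so that $\beta^{-1}\Omega$ is the region on the other side, and put $\alpha'=\beta\alpha\beta^{-1}\in\Gamma'$. Then $\Gamma$ is the HNN extension generated by $\Gamma'$ and $\beta$ subject to this relation.

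Let $V=\Gamma'\xi^+\cup\Gamma'\beta\xi^+$ be the set of attracting endpoints of the sides of $\Omega$. Choose an ideal triangulation of the cut surface whose edges spiral toward both boundary curves in the direction of $\alpha$. It lifts to a $\Gamma'$-invariant triangulation with vertex set $V$.

\begin{proposition}\label{prop:lift}
There are homomorphisms $\rho_t\colon\Gamma\to G$ and positive equivariant maps $F_t$ on $\Theta$ that agree with $\bx$, such that $F_t(\xi^+)$ and $F_t(\xi^-)$ are the attracting and repelling flags of $\rho_t(\alpha)$.
\end{proposition}

\begin{proof}
Choose $v\in V$ and $v'\in\beta^{-1}V$, both different from $\xi^+$. Put
\[ Z_1=\langle\alpha\rangle v\cup\{\xi^+,\xi^-\}\qquad\text{and}\qquad Z_2=\langle\alpha\rangle v'\cup\{\xi^+,\xi^-\}. \]
The point $v$ lies between two consecutive $p_k$, and $v'$ lies between two consecutive $q_k$. Attach the two corresponding orbits of triangles to the triangulation of $A$, taking their classes and shears from $\bx_t$ as in Lemma~\ref{lem:equivariant}. This extends $H_t$, without changing its holonomy, to a positive map that agrees with $\bx$ on $Z_1\cup Z_2$.

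\emph{Step 1: the cut surface.}
Lemma~\ref{lem:equivariant} gives homomorphisms $\rho_t\colon\Gamma'\to G$ and positive equivariant maps $F_t$ on $V$ that agree with $\bx$. Apply Lemma~\ref{lem:fan}(i) to both $F_t$ and $H_t$. It shows that the exponent of $\rho_t(\alpha)$ at $F_t(\xi^+)$ and the exponent of $\rho_t(\alpha')$ at $F_t(\beta\xi^+)$ are both $h_t+o(t)$.

Up to sign, each of these exponents is the sum of the shears over one period of the fan of edges at the corresponding vertex. Changing the shear of an edge by a vector changes it by that vector at both ends. The triangulation of the cut surface has an edge joining the two boundary curves. It also has an edge joining one of them to itself, because a triangle has three corners. By changing the shears of these two orbits of edges by $o(t)$, we may therefore make both exponents exactly $h_t$. The maps $F_t$ still agree with $\bx$ on $V$.

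Define $F_t(\xi^-)$ and $F_t(\beta\xi^-)$ to be the repelling flags of $\rho_t(\alpha)$ and $\rho_t(\alpha')$. By Lemma~\ref{lem:fan}(ii), $F_t$ is positive on $Z_1$ and on $\beta Z_2$. Comparing it with $H_t$ by Lemma~\ref{lem:fan}(iii) shows that it agrees with $\bx$ on each of these sets.

\emph{Step 2: regluing.}
By Lemma~\ref{lem:glue}, there is a unique element $\rho_t(\beta)\in G$ with $\rho_t(\beta)F_t(\xi^\pm)=F_t(\beta\xi^\pm)$ for which
\[ \big(F_t(\xi^+),\ \rho_t(\beta)^{-1}F_t(\beta v'),\ F_t(\xi^-),\ F_t(v)\big) \]
is positive and has the same shear as $H_t$ on $(\xi^+,v',\xi^-,v)$. The elements $\rho_t(\alpha)$ and $\rho_t(\beta)^{-1}\rho_t(\alpha')\rho_t(\beta)$ fix the same two transverse flags and have the same exponent, so they are equal. Hence $\rho_t$ extends to $\Gamma$, and $F_t$ extends equivariantly to $\Theta$.

\emph{Step 3: positivity and agreement.}
Call a subset of $\Theta$ \emph{good} if $F_t$ is positive and agrees with $\bx$ on it. Translates of good sets are good. By Lemma~\ref{lem:glue}, a polygon is good if it has a triangulation whose quadrilaterals are good. We know that $V$, $Z_1$, $Z_2$, and $\{\xi^+,v',\xi^-,v\}$ are good.

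First we show that $W=V\cup\beta^{-1}V\cup\{\xi^-\}$ is good. Triangulate the polygon
\[ \{\xi^+,\xi^-\}\cup\{\alpha^jv,\ \alpha^jv':|j|\le k\} \]
by the fan at $\xi^+$. Each quadrilateral lies in $Z_1$, lies in $Z_2$, or equals $\alpha^{-k}\{\xi^+,v',\xi^-,v\}$. When $k$ is large, any given finite subset of $W$ can be included by attaching triangulated polygons to the sides $\{\alpha^jv,\alpha^{j+1}v\}$ and $\{\alpha^jv',\alpha^{j+1}v'\}$. The new quadrilaterals lie in $V$ or in $\beta^{-1}V$. So $W$ is good.

Now let $X\subset\Theta$ be finite. Choose a finite set $\mathcal L$ of lifts whose endpoints include $X$, and which contains every lift separating two of its members. Consider a region $\gamma\Omega$ with a side in $\mathcal L$. Choose a finite polygon with vertices in $\gamma V$ that contains the attracting endpoint of each such side, and a further vertex in each gap between consecutive such sides. Triangulate it. For each side of $\gamma\Omega$ in $\mathcal L$, attach a triangle whose apex is the repelling endpoint of that side. These triangles are attached along distinct edges, and each has the given member of $\mathcal L$ as an edge.

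The polygons of the various regions fit together along the members of $\mathcal L$ into one triangulated polygon that contains $X$. Each of its quadrilaterals lies in a translate of $W$. So $X$ is good.
\end{proof}

\section{Boundary currents}\label{sec:boundary}

We can now assemble the preceding results into our main theorem.

\begin{theorem}\label{thm:main}
Let $S$ be a closed oriented surface of genus at least $2$, let $n\ge1$, and let $\mu$ be a current on $S$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\mu=\lim\mu_{\rho_t}/c_t$ for some maximal representations $\rho_t\colon\Gamma\to\Sp(2n,\R)$ and some $c_t\to\infty$;
\item $\mu$ is $(n+1)$-noncrossing;
\item $\mu=\lim\mu_{\rho_t}/t$ for some Hitchin representations $\rho_t\colon\Gamma\to\Sp(2n,\R)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Hitchin representations are maximal, so (iii) implies (i).

Assume (i), and suppose that the support of $\mu$ contains an $(n+1)$-crossing. Surround its geodesics by small boxes $I_j\times J_j$ arranged as in Proposition~\ref{prop:collar}. Their interiors have positive $\mu$-measure, so $\mu_{\rho_t}(I_j\times J_j)\to\infty$ for every $j$. This contradicts that proposition, so (ii) holds.

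Assume (ii). Take $\bx$ from Proposition~\ref{prop:sampling}, extend it by Lemma~\ref{lem:extend}, and take $\rho_t$ and $F_t$ from Proposition~\ref{prop:lift}. By Theorem~\ref{thm:hitchin}, each $\rho_t$ lifts to a Hitchin representation into $\Sp(2n,\R)$. The map $F_t$ sends attracting fixed points to attracting flags, so its Lagrangians are the values of the boundary map of $\rho_t$ on $\Theta$.

Let $R$ be a box. Since $\Theta$ and $\Xi$ are dense, we can find boxes $R\subset R'\subset R''$, as close to $R$ as we like, such that $R'$ has corners in $\Theta$ and $R''$ has corners in $\Xi$. Evaluate $\crr$ on the configuration that $\bx_t$ assigns to these eight corners. Using \eqref{eq:boxes}, we get
\[ \mu_{\rho_t}(R)\le\mu_{\rho_t}(R')=\crr(R')+o(t)\le\crr(R'')+o(t)=t\mu(R'')+o(t). \]
Hence $\limsup\mu_{\rho_t}(R)/t\le\mu(R)$. Approximating $R$ from inside gives $\liminf\mu_{\rho_t}(R)/t\ge\mu(\Int R)$ in the same way. By \eqref{eq:weak}, this proves (iii).
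\end{proof}

The theorem may also be stated without reference to the currents $\mu_\rho$, using only the lengths \eqref{eq:length}.

\begin{corollary}\label{cor:lengths}
A function $L\colon\Gamma\to\R$ is a pointwise limit of $L_{\rho_t}/c_t$, for some maximal representations $\rho_t$ into $\Sp(2n,\R)$ and some $c_t\to\infty$, if and only if $L=i(\mu,\cdot)$ for an $(n+1)$-noncrossing current $\mu$. In that case the $\rho_t$ may be taken to be Hitchin.
\end{corollary}

\begin{proof}
If $L_{\rho_t}/c_t$ converges, then the currents $\mu_{\rho_t}/c_t$ have bounded intersection with a filling curve, so a subsequence converges. Both directions now follow from Theorem~\ref{thm:main} and the continuity of $i$.
\end{proof}

In particular, the other components of the space of maximal representations contribute no limits beyond those of the Hitchin components. Also, whether a current is a limit depends only on its support. For a multicurve with positive weights, the least $n$ for which it is a limit is the largest number of its lifts that cross pairwise.

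\begin{example}
Let $\gamma$ be a closed geodesic with exactly one double point. A regular neighborhood of $\gamma$ is a pair of pants, whose boundary curves follow two monogons and a bigon. Geodesic monogons and bigons do not bound disks, so no component of $S\setminus\gamma$ is a disk. Three pairwise crossing lifts would enclose a triangle, and hence a lift of such a disk. So $\gamma$ is $3$-noncrossing, and it is a rescaled limit of Hitchin representations into $\Sp(4,\R)$. However, $\gamma$ is not a sum of measured laminations, so it is not a rescaled limit of maximal representations into $\SL(2,\R)^n$ for any $n$.
\end{example}

\begin{remark}
Theorem~\ref{thm:main} concerns the single length $L_\rho$. Parreau's compactification records all $n$ numbers $\log|z_j|$, and a noncrossing current need not determine their limits. We have described the image of its boundary in the space of currents, but not the fibers of this map. We have also not treated surfaces with punctures.
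\end{remark}

\end{document}
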